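# Random Reed–Solomon codes achieve list-decoding capacity over fields of size $O(n/\varepsilon)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alrabiah, Guo, Guruswami, Li and Zhang proved that a random Reed–Solomon code of length $n$ and dimension $k$ comes within $\varepsilon$ of the generalized Singleton bound for list size $L$ when $q\ge n+k\,2^{10L/\varepsilon}$. We prove that $q\ge (L+1)n/2$ suffices, in every characteristic, once $n\ge\exp(\mathrm{poly}(L/\varepsilon))$. As a constant independent of $\varepsilon$, $(L+1)/2$ is best possible. At gap $\varepsilon$ from capacity, the field size drops from $n\,2^{O(1/\varepsilon^2)}$ to $O(n/\varepsilon)$, which is the optimal order in characteristic two.

## 1. Introduction

For a set $S$ of $n$ field elements, let $\mathrm{RS}_k(S)=\{(f(a))_{a\in S}:\deg f<k\}$. Its rate is $R=k/n$. A code is *$(\rho,L)$-list-decodable* if every Hamming ball of radius $\rho n$ contains at most $L$ codewords. It is *$(\rho,L)$-average-radius list-decodable* if any $L+1$ distinct codewords have average distance greater than $\rho n$ from every word. The second property implies the first. The generalized Singleton bound [ST] says that $\rho\le\frac L{L+1}(1-R)+o(1)$.

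### 1.1 Previous results

Random Reed–Solomon codes attain this bound over exponentially large fields [BGM], and approach it over fields of quadratic size [GZ]. The best field size known to us is the following.

**Theorem [AGGLZ].** *Let $L\ge2$, $\varepsilon\in(0,1)$ and $q\ge n+k\,2^{10L/\varepsilon}$. For a random $n$-set $S\subseteq\mathbb F_q$, the code $\mathrm{RS}_k(S)$ is $(\frac L{L+1}(1-R-\varepsilon),L)$-average-radius list-decodable with probability at least $1-2^{-Ln}$.*

For radius $1-R-\varepsilon$ this asks for $q=n\,2^{O(1/\varepsilon^2)}$. Goyal, Guruswami, Sun and Wootters [GGSW] still treat that as the state of the art in October 2026. For random *linear* codes, the alphabet size has been reduced to $\exp(O(\varepsilon^{-1}\log L))$ [GG].

Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ] showed that Reed–Solomon codes over prime fields reach capacity on arbitrary evaluation sets, with lists of polynomial size; see also [Jer, HKS]. Those lists cannot be made constant in general [AGG]. In small characteristic they can be superpolynomial [AGG, Zhu].

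### 1.2 New results

**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $L\ge1$, $\varepsilon\in(0,1)$ and $n\ge\exp((2L/\varepsilon)^C)$. Let $D$ be any finite subset of any field, with*
$$|D|\ge\frac{L+1}{2}\,n,$$
*and let $S$ be a uniformly random $n$-subset of $D$. With probability at least $1-\exp(-\varepsilon^2n/(16L^2))$, simultaneously for all $1\le k\le n$, the code $\mathrm{RS}_k(S)$ is $(\frac L{L+1}(1-\frac kn-\varepsilon),L)$-average-radius list-decodable.*

Apply this with $D=\mathbb F_q$, with $L=\lceil(1-R)/\varepsilon\rceil$, and with $\varepsilon/L$ in place of $\varepsilon$.

**Corollary 2.** *Let $n\ge\exp((2/\varepsilon)^{C'})$, where $C'$ is an absolute constant, and let $q\ge(1+\frac{1-R}{2\varepsilon})n$. A random Reed–Solomon code of length $n$ and rate $R<1$ over $\mathbb F_q$ is $(1-R-\varepsilon,\lceil(1-R)/\varepsilon\rceil)$-average-radius list-decodable with probability $1-\exp(-\Omega(\varepsilon^6n))$.*

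Our failure probability is exponentially small, with a smaller exponent than in [AGGLZ]. Using their theorem for small $n$, we find that
$$q\ge\tfrac{L+1}2\,n+\exp(\mathrm{poly}(L/\varepsilon))$$
suffices at every length. So the exponential cost is additive rather than multiplicative. It cannot be removed, because for fixed $L\ge2$ and $R$, any code with this guarantee needs $q\ge\exp(\Omega_{L,R}(1/\varepsilon))$ [AGL].

The coefficient of $n$ is sharp in the following senses, even for the best choice of evaluation points.

**Theorem 3.** *Fix $R\in(0,1)$ and put $k=\lfloor Rn\rfloor$.*

*(a) Let $L\ge2$ and $1\le c<(L+1)/2$. For every sufficiently large integer $Q$ there is $\varepsilon>0$ such that the following holds for large $n$. If $q\le cn$ and $Q$ divides $q$ or $q-1$, then no code $\mathrm{RS}_k(S)$ of length $n$ over $\mathbb F_q$ is $(\frac L{L+1}(1-\frac kn-\varepsilon),L)$-list-decodable.*

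*(b) Let $0<\varepsilon<\min\{R/2,(1-R)/6\}$. If $n$ is large and $q\le(1-R)^2n/(36\varepsilon)$ is a power of two, then every code $\mathrm{RS}_k(S)$ of length $n$ over $\mathbb F_q$ has $\Omega_\varepsilon(n)$ codewords in some ball of relative radius $1-\frac kn-\varepsilon$.*

Part (a) covers all large fields of any fixed characteristic, and infinitely many prime fields.

The proof of Theorem 1 also gives a subexponential list bound for *every* Reed–Solomon code. We know of no earlier such bound up to capacity in small characteristic.

**Theorem 4.** *There is an absolute constant $C$ such that, for $\varepsilon,\delta\in(0,1)$ and $n\ge\exp((2/(\varepsilon\delta))^C)$, every Reed–Solomon code of length $n$ and rate $R$, over any field, is $(1-R-\varepsilon,e^{\delta n})$-list-decodable.*

### 1.3 Method and credits

The factor $2^{O(L/\varepsilon)}$ in [AGGLZ] comes from a union bound over $2^{\Theta(Ln)}$ agreement hypergraphs. We take a union bound over only $e^{o(n)}$ objects.

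A bad list produces a polynomial module whose basis degrees have a large gap. The basis vectors below the gap span a subspace over $F(X)$, which we call *isolated*. Sections 2–4 show that isolated subspaces have only $e^{o(n)}$ rank patterns on $D$. Sections 5–6 show that each pattern is exponentially unlikely to give a bad list on $S$. The GM-MDS theorem is not used.

Several ideas come from earlier work.

- Section 3 extends the hidden-derivative interpolation of [BCPZZ] from polynomials to subspaces. The harmonic sum in it also appears in Demailly's work on jet differentials [Dem].
- Subspaces over $F(X)$ were used for random Reed–Solomon codes in [LMS].
- Counting zero patterns by linear independence is due to [RBG].
- The minimal agreement hypergraph comes from [GLSTW, AGGLZ].
- Section 5 uses the idea of principal partitions [Nar].
- Theorem 3(b) is a padded form of the construction in [BKR], as adapted in [AGGLZ].

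## 2. Isolated subspaces

List-decodability over a field implies list-decodability over any subfield containing the evaluation points. So in Sections 2–6 we take $F$ algebraically closed, and put $K=F(X)$. Logarithms are natural, and $x_+=\max(x,0)$.

The degree of a polynomial vector is the largest degree of its entries. Every submodule $M\subseteq F[X]^r$ has a *reduced basis* $b_1,\dots,b_s$ [For]. This is a basis, with degrees $k_1\le\dots\le k_s$, such that $\deg\sum g_ib_i=\max_i(\deg g_i+k_i)$ for all polynomials $g_i$. Hence the space $M_{<x}$ of elements of degree less than an integer $x$ satisfies
$$\dim_F M_{<x}=\sum_i(x-k_i)_+.\tag{1}$$
Put $\deg M=\sum k_i$. By (1), passing to a submodule of finite codimension $c$ raises the degree by $c$.

For a $K$-subspace $U\subseteq K^r$ and $a\in F$, define
$$U^\circ=U\cap F[X]^r,\qquad h(U)=\deg U^\circ,\qquad U_a=\{f(a):f\in U^\circ\}.$$
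A basis of $U^\circ$ evaluates at $a$ to a basis of $U_a$, because an element of $U^\circ$ vanishing at $a$ can be divided by $X-a$ within $U^\circ$.

Fix a set $D\subset F$ of size $\nu$ and integers $\kappa\ge r\ge2$. For each $a\in D$, fix linear forms $\lambda_{a,1},\dots,\lambda_{a,\kappa}$ spanning the dual of $F^r$. For a set of *constraints* $\Gamma\subseteq D\times[\kappa]$, let
$$M_\Gamma=\{f\in F[X]^r:\lambda_{a,i}(f(a))=0\text{ for all }(a,i)\in\Gamma\}.$$
This module contains $\prod_{a\in D}(X-a)\cdot F[X]^r$. It therefore has rank $r$, and its reduced degrees are at most $\nu$. The evaluation map $U^\circ\to\bigoplus_{a\in D}U_a$ is onto by interpolation, so
$$\deg(M_\Gamma\cap U)=h(U)+\sum_{a\in D}\operatorname{rank}\{\lambda_{a,i}|_{U_a}:(a,i)\in\Gamma\}.\tag{2}$$

**Definition.** A subspace $U$ of dimension $s$, with $1\le s<r$, is *$\gamma$-isolated* if it is spanned by the first $s$ vectors of a reduced basis of some $M_\Gamma$ with $k_{s+1}-k_s\ge\gamma\nu$. Its *pattern* consists of $s$, $h(U)$, and the ranks of $\{\lambda_{a,i}|_{U_a}:i\in I\}$ for all $a\in D$ and $I\subseteq[\kappa]$.

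**Theorem 5.** *Let $\gamma,\delta\in(0,1)$ and $\Theta=r\log(2\kappa)/(\gamma\delta)$. If $\nu\ge\exp(\Theta^{C_0})$, where $C_0$ is an absolute constant, then the $\gamma$-isolated subspaces have at most $e^{\delta\nu}$ patterns.*

The proof runs to the end of Section 4. We write "isolated" for "$\gamma$-isolated".

**Lemma 6.** *Let $U$ be isolated of dimension $s$. Some $M_\Gamma$ has a reduced basis consisting of $s$ vectors of degree $k'$ that span $U$ and $r-s$ vectors of degree $k''$, where $k'+\gamma\nu\le k''\le\nu$.*

*Proof.* Let $M$ be the module in the definition, and put $k'=k_s$ and $k''=k_{s+1}$. Then $M_{<k''}\subseteq U$ and $\dim M_{<k''}=\dim M_{<k'}+s(k''-k')$.

No nonzero vector of degree less than $\nu$ satisfies all available constraints. So we can add $\dim M_{<k'}$ constraints and leave no nonzero solution of degree less than $k'$. The solutions of degree less than $k''$ still have dimension at least $s(k''-k')$. Among the old and new constraints, choose a subset $\Gamma$ that is a basis of their span as functionals on $F[X]^r_{<k''}$. This does not change the solutions of degree less than $k''$.

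All reduced degrees of $M_\Gamma$ are at least $k'$. The basis vectors of degree less than $k''$ lie in $U$, so there are at most $s$ of them. By (1) there are exactly $s$, all of degree $k'$. Thus
$$|\Gamma|=rk''-s(k''-k')=sk'+(r-s)k''.$$
Since $\deg M_\Gamma\le|\Gamma|$, the remaining degrees all equal $k''$. ∎

There are finitely many isolated subspaces, since each is determined by $\Gamma$ and $s$. As $F$ is infinite, we can choose coordinates on $F^r$ so that, for every isolated $U$ and every $a\in D$, the first $\dim U$ coordinates are independent on $U_a$. We use these coordinates in Sections 3 and 4.

Let the columns of $\binom{P_1}{P_2}$ be a reduced basis of $U^\circ$, with $P_1$ square. Then
$$U=\{(y,A_Uy):y\in K^s\},\qquad A_U=P_2P_1^{-1},\tag{3}$$
and $\det P_1$ has no zero in $D$.

## 3. Differential relations

Let $\eta\in(0,1)$, to be chosen later, and put $\theta=\eta\gamma/(10r)$. For an integer $d$ and a set $J\subseteq\{0,\dots,d-1\}$, write
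$$H(J)=\sum_{j\in J}\frac1{j+1},\qquad H=\sum_{j=0}^{d-1}\frac1{j+1}.$$
Take the least $d$ for which
$$\xi:=7(r+1)e^{-\theta H/2}<\frac{\theta}{2r\kappa^r}.\tag{4}$$
Set $m=dH$ and $N=\lfloor2rm\rfloor$. Note that $\theta m\ge1$. Call $J$ *heavy* if $H(J)\ge\eta H$.

Let $\mathcal O=K[\tau]/(\tau^d)$, identified with $K^d$. The *jet* of $\varphi\in K$ is
$$\hat\varphi=\varphi(X+\tau)=\sum_{j<d}\varphi^{[j]}\tau^j\in\mathcal O,$$
where the $\varphi^{[j]}$ are Hasse derivatives. Taking jets is a ring homomorphism. We apply it to matrices entrywise.

**Proposition 7.** *Fix $s$, a position in an $(r-s)\times s$ matrix, and a heavy set $J$. There is a nonzero $\Phi\in K[Y_j:j\in J]$ of degree at most $N$ with the following property. For every isolated $U$ of dimension $s$, the entry $\varphi$ of $A_U$ in that position satisfies $\Phi((\varphi^{[j]})_{j\in J})=0$.*

*Proof.* Let the position be $(i_0-s,l_0)$, where $s<i_0\le r$. Introduce variables $Y_{ij}$, for $i\in[r]$ and $0\le j<d$, as coordinates on $\mathcal O^r$. Give $Y_{ij}$ weight $j+1$. Call a monomial *typical* if

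- its degree in each row $(Y_{ij})_j$ lies in $[(1-\theta)m,(1+\theta)m]$, and
- its degree in $(Y_{i_0j})_{j\in J}$ is at least $(\eta-\theta)m$.

**Step 1: choosing a weight bound.** Let $p(W)$ count the monomials of weight at most $W$, and let $p_0(W)$ count the atypical ones among them. We claim that some integer $W\ge0$ satisfies
$$p_0(W)+p(W-\lceil\theta m\rceil)\le\xi\,p(W).\tag{5}$$

Choose a monomial with probability proportional to $e^{-\mathrm{weight}/d}$. Its exponents are distributed as $\lfloor dE_{ij}/(j+1)\rfloor$, where the $E_{ij}$ are independent exponential variables of mean one.

Fix a row $i$ and an index set $I$, and let $Z=\sum_{j\in I}(E_{ij}-1)/(j+1)$. Since $-x-\log(1-x)\le x^2$ for $|x|\le1/2$, we have $\mathbb E e^{\pm Z/2}\le e^{\pi^2/24}<e^{1/2}$. Rounding changes the degree in these variables by at most $d$. So that degree differs from $dH(I)$ by more than $\theta m$ with probability at most
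$$\Pr[|Z|>\theta H-1]\le6e^{-\theta H/2}.$$
The monomial is therefore atypical with probability at most $6(r+1)e^{-\theta H/2}$. Consequently
$$\frac{\sum_{W\ge0}e^{-W/d}\big(p_0(W)+p(W-\lceil\theta m\rceil)\big)}{\sum_{W\ge0}e^{-W/d}p(W)}=\Pr[\text{atypical}]+e^{-\lceil\theta m\rceil/d}\le\xi.$$
This proves the claim. Fix such a $W$.

**Step 2: interpolation.** Let $\mathcal V$ be the space of combinations of typical monomials of weight at most $W$, with coefficients in $F[X]$ of degree at most $\theta m\nu$. By (5), $\dim_F\mathcal V\ge\theta m\nu\,p(W)/2$. Put $\mu=\lfloor(1-2\theta)m\rfloor$, so that $\mu\ge(1-3\theta)m$.

Consider the pairs $(a,\Lambda)$, where $a\in D$ and $\Lambda$ is a nonzero space spanned by some of the forms $\lambda_{a,i}$. There are at most $\nu\kappa^r$ pairs. For each, let $c=\dim\Lambda$ and $T=X-a$. Choose $g\in GL_r(F)$ whose first $c$ rows span $\Lambda$, and put
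$$B_{a,\Lambda}=g^{-1}\operatorname{diag}(\underbrace{T,\dots,T}_{c},1,\dots,1).$$
With new variables $G=(G_{ij})$, impose on $Q\in\mathcal V$ the condition
$$Q(X,\hat B_{a,\Lambda}G)\equiv0\pmod{T^{c\mu}}\quad\text{in }F[X,G].\tag{6}$$

We bound the rank of this $F$-linear condition. The substitution by $g^{-1}$ preserves weight, so it produces an $F[X]$-combination of monomials of weight at most $W$. The diagonal matrix then substitutes
$$Y_{ij}\mapsto TG_{ij}+G_{i,j-1}\quad(i\le c),\qquad Y_{ij}\mapsto G_{ij}\quad(i>c),$$
where $G_{i,-1}=0$.

Modulo $T^{c\mu}$, the $F[X]$-multiples of each atypical monomial contribute dimension at most $c\mu$. A typical monomial has at least $c(1-\theta)m$ factors in the first $c$ rows. In any term of its expansion that survives modulo $T^{c\mu}$, at least $\theta m$ of these factors contribute $G_{i,j-1}$. Each such factor lowers the weight by one. So all these terms have weight at most $W-\lceil\theta m\rceil$.

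By (5), condition (6) has rank at most $c\mu\xi p(W)\le rm\xi p(W)$. By (4), the total rank over all pairs is less than $\dim\mathcal V$. Fix a nonzero $Q\in\mathcal V$ satisfying every condition (6).

**Step 3: high multiplicity along each isolated subspace.** Let $U$ be isolated of dimension $s$. Let the columns of $P$ be the basis from Lemma 6. Let $\Lambda_a$ be the span of the forms imposed at $a$ by the set $\Gamma$ of that lemma, and put $c_a=\dim\Lambda_a$. Applying (2) to $K^r$ gives
$$\sum_ac_a=rk'+(r-s)(k''-k').$$

When $c_a>0$, the matrix $B_{a,\Lambda_a}^{-1}P$ has polynomial entries. Thus (6) shows that $Q(X,\hat PG)$ is divisible by $\prod_a(X-a)^{c_a\mu}$.

Consider a monomial in $G$ that occurs in $Q(X,\hat PG)$. Let $e'$ be its degree in the first $s$ rows and $e''$ its degree in the others. Then $e'+e''\le r(1+\theta)m$. Its coefficient has degree at most $\theta m\nu+e'k'+e''k''$ in $X$. Hence
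$$\theta m\nu+r(1+\theta)mk'+e''(k''-k')\ge(1-3\theta)m\big(rk'+(r-s)(k''-k')\big).$$
Using $k'\le\nu$ and $k''-k'\ge\gamma\nu$, we obtain
$$e''\ge(1-3\theta)(r-s)m-\frac{(4r+1)\theta m}{\gamma}\ge(r-s-0.8\eta)m.$$

The map $G\mapsto\hat PG$ is a $K$-linear automorphism of $\mathcal O^r$. It sends the subspace where the last $r-s$ rows vanish onto
$$\mathcal J(U)=\{(y,\hat A_Uy):y\in\mathcal O^s\}.$$
So $Q$, as a polynomial over $K$, has multiplicity at least $(r-s-0.8\eta)m$ at every point of $\mathcal J(U)$.

**Step 4: elimination.** Call the variables in the first $s$ rows, and the $Y_{i_0j}$ with $j\in J$, *retained*. By typicality, the degree of $Q$ in the other variables is at most
$$(r-s)(1+\theta)m-(\eta-\theta)m\le(r-s-0.9\eta)m.$$
Fix the retained variables at their values at a point of $\mathcal J(U)$. The resulting polynomial has a zero whose multiplicity exceeds this degree bound, so it vanishes identically.

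Write $Q$ as a polynomial in the other variables, and let $Q_0$ be a nonzero coefficient. We have shown that $Q_0$, a polynomial in the retained variables, vanishes on every $\mathcal J(U)$.

Let $u\in\mathcal O^s$ be the $l_0$-th unit vector. With $sd$ variables $z$, expand
$$Q_0(u+z,Y)=\sum_\alpha z^\alpha\Phi_\alpha(Y),\qquad Y=(Y_{i_0j})_{j\in J}.$$
Choose $\alpha$ of least total degree with $\Phi_\alpha\ne0$. At the point of $\mathcal J(U)$ with $y=u+z$, the vector $Y$ equals $(\varphi^{[j]})_{j\in J}$ plus a linear function of $z$. Substituting gives a polynomial in $z$ that is identically zero, since $K$ is infinite. Its coefficient of $z^\alpha$ is $\Phi_\alpha((\varphi^{[j]})_{j\in J})$. Take $\Phi=\Phi_\alpha$. ∎

## 4. Counting patterns

Fix $s$, and consider the isolated subspaces of dimension $s$. We show that most Taylor coefficients of $A_U$ are determined by earlier ones, and use this to bound the number of patterns.

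### 4.1 Patterns as zero sets

Interpolate forms $\lambda_i(X)$, with coefficients of degree less than $\nu$, so that $\lambda_i(a)=\lambda_{a,i}$ for $a\in D$. For an $s$-subset $I\subseteq[\kappa]$, let $\lambda_I$ be the matrix with rows $\lambda_i$, $i\in I$. Put
$$\psi_I(U)=\det\left(\lambda_I\binom{\mathrm{Id}}{A_U}\right)\in K.$$
This is a fixed polynomial of degree at most $r$ in the entries of $A_U$, with coefficients in $F[X]$.

By (3), $\psi_I(U)=\det\big(\lambda_I\binom{P_1}{P_2}\big)/\det P_1$. By (2), $h(U)\le s\nu$. So $\psi_I(U)$ has no pole in $D$ and has degree at most $2r\nu$. Here the degree of a rational function is its number of poles on $\mathbb P^1$, with multiplicity.

Let $Z_I(U)$ be the set of zeros of $\psi_I(U)$ in $D$. The forms indexed by $I$ give a basis of $U_a^*$ exactly when $a\notin Z_I(U)$. Thus $h(U)$ and the sets $Z_I(U)$ determine the pattern.

### 4.2 Nonsingular equations

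**Lemma 8.** *Suppose a nonzero polynomial over $K$ of degree at most $N$ vanishes on $\Sigma\subseteq K^J$. Then there are at most $N$ polynomials in $F[X][Y_j:j\in J]$, of degree at most $N$ in $Y$, such that at each point of $\Sigma$ one of them vanishes with nonzero gradient in $Y$.*

*Proof.* Assume $\Sigma\neq\emptyset$, and take a nonzero $\Phi$ of least degree vanishing on it. Suppose all its partial derivatives are the zero polynomial. Then the characteristic is some $p>0$, and $\Phi$ involves only $p$-th powers of the variables. Since $1,X,\dots,X^{p-1}$ is a basis of $K$ over $K^p$, we can write $\Phi=\sum_{i<p}X^i\Phi_i^p$. For the same reason, every $\Phi_i$ vanishes on $\Sigma$. This contradicts minimality.

So some partial derivative is a nonzero polynomial of smaller degree. It vanishes on the points of $\Sigma$ where the gradient of $\Phi$ is zero. Apply induction to those points, and clear denominators. ∎

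For each matrix position, apply Proposition 7 and Lemma 8 to every heavy $J$. This gives a family of at most $2^dN$ polynomials for that position.

Let $\varphi$ be an entry of $A_U$. Call $j$ a *pivot* of $\varphi$ if some $\Phi$ in the family for its position satisfies
$$\Phi(\hat\varphi)=0,\qquad\partial_j\Phi(\hat\varphi)\ne0,\qquad\partial_{j'}\Phi(\hat\varphi)=0\quad(j'>j),\tag{7}$$
where $\partial_j=\partial/\partial Y_j$. Every heavy set contains a pivot. Therefore the set of non-pivots is not heavy.

Divide the subspaces into *classes* by recording

- the pivots of each entry, with one witnessing $\Phi$ for each pivot;
- the height $h(U)$;
- for each $I$, the degree of $\psi_I(U)$, or the fact that $\psi_I(U)=0$.

The number of classes is at most
$$(2^dN+1)^{r^2d}\,(2r\nu+2)^{\kappa^r+1}.\tag{8}$$
Fix one class. It is finite, so we can choose $b\in F\setminus D$ at which all entries of its matrices are regular and all the recorded functions $\partial_j\Phi(\hat\varphi)$ are nonzero. Put $T=X-b$ and expand each entry as $\varphi=\sum_l\varphi_lT^l$. We regard the coefficients $\varphi_l$ as $F$-valued functions on the class.

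### 4.3 Few Taylor coefficients are free

Fix an entry $\varphi$. Call an index $l$ *free* if $\binom lj=0$ in $F$ for every pivot $j$.

**Lemma 9.** *An interval of $x$ nonnegative integers contains at most $\eta(x+d)$ free indices.*

*Proof.* Let $J$ be the set of non-pivots. If $|J\cap[0,d')|\ge\eta d'$ for every $1\le d'\le d$, then summation by parts gives $H(J)\ge\eta H$. This is false, so $|J\cap[0,d')|<\eta d'$ for some such $d'$.

For each $l\ge0$, the matrix $\big(\binom{l+i}j\big)_{0\le i,j<d'}$ has determinant one. Indeed, Vandermonde's identity writes it as a product of two unitriangular matrices. Its rows with $l+i$ free are therefore independent, and they are supported on $J\cap[0,d')$. So any $d'$ consecutive indices include fewer than $\eta d'$ free ones. Cover the interval by $\lceil x/d'\rceil$ such windows. ∎

Suppose $l>3d$ is not free. Choose a pivot $j$ with $\binom lj\ne0$, and let $\Phi$ be its witness. Put $\sigma_j=(\partial_j\Phi(\hat\varphi))(b)$ and $\varphi_{<l}=\sum_{i<l}\varphi_iT^i$.

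Expand $\Phi$ about $\hat\varphi$. Terms at least quadratic in the jet of $\varphi-\varphi_{<l}$ have order at least $2(l-d)>l$ in $T$. By (7),
$$\Phi(\widehat{\varphi_{<l}})=-\sigma_j\binom lj\varphi_lT^{l-j}+O(T^{l-j+1}).$$
Compare coefficients of $T^{l-j}$. Throughout the class, $\varphi_l$ is a fixed $F$-linear combination of terms
$$\sigma_j^{-1}\varphi_{l_1}\cdots\varphi_{l_v},\qquad v\le N,\quad l_i<l,\quad\sum_i(l_i-d)_+\le l.\tag{9}$$

For every entry, introduce the following *generators*.

- The *initial* generators are $\varphi_0,\dots,\varphi_{3d}$ and the $\sigma_j^{-1}$. Each has weight $1/(N+1)$. There are at most $5d$ of them.
- The *free* generators are the $\varphi_l$ with $l$ free and $3d<l\le6r\nu$. The weight of $\varphi_l$ is $l-3d$.

Let $\mathcal A_x$ be the space of functions on the class spanned by monomials of weight at most $x$ in the generators of all entries. Clearly $\mathcal A_x\mathcal A_y\subseteq\mathcal A_{x+y}$.

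We claim that $\varphi_l\in\mathcal A_{l-3d}$ for $3d<l\le6r\nu$. This is immediate for free $l$. Otherwise use induction and (9). In each term, the initial generators have total weight at most one. The remaining factors have total weight at most $\sum_i(l_i-3d)_+$. If at most one $l_i$ exceeds $3d$, this sum is at most $l-3d-1$ because $l_i<l$. If two or more do, it is at most $l-4d$. This proves the claim.

In particular,
$$\varphi_l\in\mathcal A_{l+1}\qquad(0\le l\le6r\nu).\tag{10}$$

### 4.4 Patterns give independent functions

We use Kronecker's criterion. *If a rational function $\chi=\sum_{l\ge0}\chi_lT^l$ has degree at most $g$, then $\det(\chi_{i+j-1})_{1\le i,j\le g}\ne0$ if and only if its degree is exactly $g$.*

To see this, put $z=1/T$ and write $\chi=f_1(z)/f_2(z)$ with $\deg f_2=g$, allowing common factors. The matrix represents the pairing $(u,v)\mapsto[z^{-1}](uv\chi)$ on $F[z]/(f_2)$. This pairing is nondegenerate exactly when $f_1$ and $f_2$ are coprime.

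Ignore the sets $I$ for which $\psi_I$ is zero on the class. For each other $I$ and each $Z\subseteq D$, put
$$\chi=\psi_I(U)\prod_{a\in D\setminus Z}\frac{X-b}{X-a},\qquad g=\deg\psi_I(U)+|D\setminus Z|\le3r\nu.$$
The number $g$ is constant on the class. Counting poles shows that $\deg\chi\le g$, with equality exactly when $Z_I(U)\subseteq Z$.

Let $\Delta_{I,Z}(U)$ be the determinant in Kronecker's criterion. It is nonzero exactly when $Z_I(U)\subseteq Z$. By (10), $\chi_l\in\mathcal A_{l+r}$ for $l\le6r\nu$. Hence $\Delta_{I,Z}\in\mathcal A_{21r^2\nu^2}$.

For each tuple $\mathbf Z=(Z_I)_I$ of zero sets occurring in the class, put
$$\Delta_{\mathbf Z}=\prod_I\Delta_{I,Z_I}\in\mathcal A_{W^*},\qquad W^*=21\kappa^rr^2\nu^2.$$
These functions are linearly independent. In a nontrivial relation, take an inclusion-maximal $\mathbf Z$ with nonzero coefficient, and evaluate at a subspace having those zero sets. Exactly one term survives, which is impossible. So the class has at most $\dim\mathcal A_{W^*}$ patterns.

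### 4.5 Proof of Theorem 5

There are at most $((N+1)W^*+1)^{5r^2d}$ monomials of weight at most $W^*$ in the initial generators.

Our parameters will satisfy $d\le\nu$. Then Lemma 9 gives at most $f=7r\eta\nu$ free generators for each entry. Their weights are distinct positive integers, at most $6r\nu$. Put $\beta=\eta\nu/W^*$, and let $w$ range over the weights of all free generators. The number of monomials of weight at most $W^*$ in these generators is at most
$$e^{\beta W^*}\prod_w\frac1{1-e^{-\beta w}}\le e^{\eta\nu}\prod_w\frac2{\beta w}.$$
Since $f\le2/\beta$, an entry with $f'\le f$ free generators contributes to the last product at most
$$\frac{(2/\beta)^{f'}}{f'!}\le\Big(\frac{2e}{\beta f}\Big)^f\le\Big(\frac{17r\kappa^r}{\eta^2}\Big)^{f}.$$
There are at most $r^2$ entries. Therefore
$$\log\dim\mathcal A_{W^*}\le5r^2d\log((N+1)W^*+1)+\eta\nu\Big(1+7r^3\log\frac{17r\kappa^r}{\eta^2}\Big).$$

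Take $\eta=\Theta^{-C_1}$ for a large absolute constant $C_1$. The second term is then at most $\delta\nu/2$. By (4), $\log d\le\Theta^{O(1)}$. So the first term, the logarithm of (8), and $\log r$ for the choice of $s$ together amount to at most $\exp(\Theta^{O(1)})\log\nu$. If $C_0$ is large and $\nu\ge\exp(\Theta^{C_0})$, this is at most $\delta\nu/2$, and also $d\le\nu$. ∎

### 4.6 Proof of Theorem 4

Let $y\in F^S$ be a received word. Choose a set $S'$ of $k$ points outside $S$. Put $D=S\cup S'$ and $v=\prod_{a\in S'}(X-a)$. Take $r=2$ and $\kappa=3$. Use the forms $x_1,x_2$ at every point. The third form is $y_ax_1-v(a)x_2$ at $a\in S$, and is arbitrary on $S'$.

Suppose $\deg f<k$ and $f$ agrees with $y$ on a set $A$ with $|A|\ge k+\varepsilon n$. Impose $x_1$ on $S'$ and the third form on $A$. The resulting module has degree $k+|A|$ and contains $(v,f)$, which has degree $k$. Hence $k_1\le k$ and $k_2\ge k+\varepsilon n$, so $K\cdot(v,f)$ is $(\varepsilon/2)$-isolated.

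The pattern of this line determines where $f$ agrees with $y$, and hence determines $f$. Since $n\le\nu\le2n$, Theorem 5 with $\delta/2$ gives the result. ∎

## 5. A height inequality

The next lemma is the source of the constant $(L+1)/2$. For a finite set $e$, write $\operatorname{wt}(e)=(|e|-1)_+$.

**Lemma 10.** *Let $|V|=t\ge1$. Let $p_v\in F[X]^\rho$, for $v\in V$, be row vectors that span $K^\rho$ and are nonzero at every point of $F$. Let $h$ be the largest degree of their $\rho\times\rho$ minors. For $e\subseteq V$ and $a\in F$, put*
$$c_a(e)=\big(\dim\operatorname{span}\{p_v(a):v\in e\}-1\big)_+.$$
*Then there is a function*
$$w(e)=\sigma\operatorname{wt}(e)-\sum_{A\subsetneq V}\alpha_A\operatorname{wt}(e\cap A),\qquad0\le\sigma\le1,\quad\alpha_A\ge0,\tag{11}$$
*with $w(V)=\rho-1$, and there are numbers $z_a\ge0$, such that*
$$c_a(e)\ge w(e)-z_a\quad\text{for all }a,e,\qquad\sum_{a\in F}z_a\le\frac t2h.\tag{12}$$

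*Proof.* For nonempty $A\subseteq V$, let $c(A)=\dim\operatorname{span}_K\{p_v:v\in A\}-1$. If $|A|\ge2$, define
$$\sigma(A)=\max\frac{c(A)-\sum_{j=1}^gc(A_j)}{g-1},$$
where the maximum is over partitions of $A$ into $g\ge2$ nonempty blocks $A_j$. Put $\sigma(A)=0$ for singletons. The partition into singletons gives $\sigma(A)\ge0$, and subadditivity of rank gives $\sigma(A)\le1$.

We prove the lemma with $\sigma=\sigma(V)$, by induction on $t$. For $t=1$, take $w=0$ and $z_a=0$. For $t\ge2$, fix a maximizing partition $A_1,\dots,A_g$ of $V$, and write $A_J=\bigcup_{j\in J}A_j$.

Refining a block cannot increase the ratio, so $\sigma(A_j)\le\sigma$. Merging the blocks in a nonempty proper subset $J\subset[g]$ cannot increase it either, so
$$c(A_J)\ge\sum_{j\in J}c(A_j)+\sigma(|J|-1).\tag{13}$$
For $J=[g]$, (13) holds with equality.

**The blocks.** Let the rows of $C_j$ be a basis of $(\operatorname{span}_K\{p_v:v\in A_j\})^\circ$. For $v\in A_j$, write $p_v=p'_vC_j$ with $p'_v$ a polynomial vector. The matrix $C_j(a)$ has full row rank for every $a$. So the $p'_v$ satisfy the hypotheses of the lemma and define the same functions $c$ and $c_a$ on subsets of $A_j$.

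Let $h_j$ be the largest degree of their maximal minors. Induction gives $w_j$ and $z^j_a$, with $\sum_az_a^j\le|A_j|h_j/2$. Define
$$w(e)=\sigma\operatorname{wt}(e)-\sum_j\big(\sigma\operatorname{wt}(e\cap A_j)-w_j(e\cap A_j)\big).$$
This has the form (11), because $\sigma(A_j)\le\sigma$. If a nonempty set $e$ meets exactly the blocks indexed by $J$, then
$$w(e)=\sigma(|J|-1)+\sum_{j\in J}w_j(e\cap A_j).\tag{14}$$
In particular, $w(V)=c(V)=\rho-1$.

**A random basis.** Fix $i\in[g]$. On subsets $J\subseteq[g]\setminus\{i\}$, the function $J\mapsto c(A_i\cup A_J)-c(A_i)$ is monotone and submodular, and vanishes at $\emptyset$. By (13), the vector $(c(A_j)+\sigma)_{j\ne i}$ lies in its base polytope.

By Edmonds' theorem [Edm], every point of a base polytope is a convex combination of greedy vectors. A greedy vector lists the successive increments of the function along some ordering. Here each greedy vector is realized by extending the rows of $C_i$ to a basis, one block at a time.

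We thus obtain a random set $B\subseteq V\setminus A_i$ such that the rows of $C_i$ and the $p_v$, $v\in B$, form a basis of $K^\rho$, and
$$\mathbb E|B\cap A_j|=c(A_j)+\sigma\qquad(j\ne i).$$
Let $\Delta_B$ be the determinant of this basis. Multiplying it by a maximal minor of $(p'_v)_{v\in A_i}$ gives, up to sign, a maximal minor of $(p_v)_{v\in V}$. Hence $\deg\Delta_B\le h-h_i$, and in particular $h_i\le h$. Put $y_a^i=\mathbb E\operatorname{ord}_a\Delta_B$. Then $\sum_ay_a^i\le h-h_i$.

**The rank bound.** Let $e$ meet exactly the blocks indexed by $J$, and let $i\in J$. Let $W_j$ be the row space of $C_j(a)$. The space $\sum_{j\in J}W_j$ contains the rows of $C_i(a)$ and all $p_v(a)$ with $v\in B\cap A_J$. The corank at $a$ of a square polynomial matrix is at most the order of its determinant at $a$. Taking expectations gives
$$\dim\sum_{j\in J}W_j\ge1+\sum_{j\in J}c(A_j)+\sigma(|J|-1)-y_a^i.$$
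The vectors $p_v(a)$, $v\in e\cap A_j$, span a subspace of codimension $c(A_j)-c_a(e\cap A_j)$ in $W_j$. Therefore
$$c_a(e)\ge\sigma(|J|-1)+\sum_{j\in J}c_a(e\cap A_j)-y_a^i.$$

If $|J|\ge2$, we can choose $i\in J$ with $y_a^i\le\frac12\sum_{j=1}^gy_a^j$. If $|J|=1$, the last inequality holds without the term $y_a^i$. By (14), the first part of (12) holds with
$$z_a=\sum_{j=1}^g\big(z_a^j+\tfrac12y_a^j\big).$$
Finally, since $h_j\le h$,
$$\sum_az_a\le\frac12\sum_j\big((|A_j|-1)h_j+h\big)\le\frac t2h.\qquad∎$$

## 6. Proof of Theorem 1

We may sample $S$ by first choosing a random subset of $D$ of size $\nu=\lceil(L+1)n/2\rceil$. So assume $|D|=\nu$. Then $n\le\nu\le Ln$. Set
$$\gamma=\frac\varepsilon{2L^2},\qquad\delta=\frac{\varepsilon^2}{32L^3}.$$

For each $3\le t\le L+1$, take $r=t-1$. At every point of $D$, use the $\binom t2$ forms $x_i-x_j$ with $1\le i<j\le t$, where $x_t=0$. If $C$ is large, Theorem 5 applies. Over all $t$, the isolated subspaces have at most $L\exp(\varepsilon^2n/(32L^2))$ patterns.

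**A good event.** Let $U$ be isolated of dimension $s$. For $e\subseteq[t]$, let $c_a(U,e)$ be the rank on $U_a$ of the forms $x_i-x_j$ with $i,j\in e$. This depends only on the pattern of $U$.

Choose one $U$ for each pattern, and let the columns of $P$ be a reduced basis of $U^\circ$. Apply Lemma 10 to
$$p_v=(1,\text{row }v\text{ of }P)\quad(v<t),\qquad p_t=(1,0,\dots,0).$$
Here $\rho=s+1$, the maximal minors have degree at most $h(U)$, and $c_a(e)=c_a(U,e)$. We obtain $w$ and $(z_a)$, which we use for every subspace with this pattern. Since $w(e)\le L$, we may replace $z_a$ by $\min(z_a,L)$.

The hypothesis on $|D|$ gives
$$\mathbb E\sum_{a\in S}z_a\le\frac n\nu\cdot\frac t2\,h(U)\le h(U).$$
Hoeffding's inequality holds for sampling without replacement [Hoe]. It gives
$$\Pr\Big[\sum_{a\in S}z_a>h(U)+\frac{\varepsilon n}4\Big]\le\exp\Big(-\frac{\varepsilon^2n}{8L^2}\Big).$$
Take a union bound over patterns. With probability at least $1-\exp(-\varepsilon^2n/(16L^2))$, every isolated $U$ and every choice of sets $e_a\subseteq[t]$ satisfy
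$$h(U)+\sum_{a\in S}c_a(U,e_a)\ge\sum_{a\in S}w(e_a)-\frac{\varepsilon n}4.\tag{15}$$
This event does not depend on $k$. Assume it holds.

**There is no bad list.** Put $k^*=k+\varepsilon n$. Suppose distinct polynomials $f_1,\dots,f_{L+1}$ of degree less than $k$ have total distance at most $L(n-k^*)$ from a word $y$. Let $e_a=\{j:f_j(a)=y_a\}$ for $a\in S$. Then
$$\sum_{a\in S}\operatorname{wt}(e_a)\ge(L+1)n-L(n-k^*)-n=Lk^*.$$
Choose a minimal $V\subseteq[L+1]$ with $|V|\ge2$ and $\sum_a\operatorname{wt}(e_a\cap V)\ge k^*\operatorname{wt}(V)$. Relabel $V$ as $[t]$, replace $e_a$ by $e_a\cap V$, and put $r=t-1$. By minimality,
$$\sum_{a\in S}\operatorname{wt}(e_a)\ge rk^*,\qquad\sum_{a\in S}\operatorname{wt}(e_a\cap A)\le k^*\operatorname{wt}(A)\quad(A\subsetneq V).\tag{16}$$

Let $\Gamma$ impose $x_i-x_j$ at $a\in S$ whenever $i,j\in e_a$. Let $k_1\le\dots\le k_r$ be the reduced degrees of $M_\Gamma$. This module contains the nonzero vector $(f_j-f_t)_{j<t}$, so $k_1<k$. Its degree is $\sum_a\operatorname{wt}(e_a)\ge rk^*$, so $k_r\ge k^*$. In particular, $t\ge3$.

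The sequence $\min(k_i,k+\varepsilon n/2)$ rises by more than $\varepsilon n/2$ in fewer than $L$ steps. Hence some $s$ with $1\le s<r$ satisfies
$$k_s<k+\frac{\varepsilon n}2,\qquad k_{s+1}-k_s\ge\frac{\varepsilon n}{2L}\ge\gamma\nu.$$
The first $s$ basis vectors span an isolated subspace $U$, and they form a reduced basis of $M_\Gamma\cap U$.

By (11) and (16), the function $w$ attached to $U$ satisfies $\sum_aw(e_a)\ge k^*w(V)=sk^*$. Now (2) and (15) give
$$s\Big(k+\frac{\varepsilon n}2\Big)>\sum_{i\le s}k_i=h(U)+\sum_{a\in S}c_a(U,e_a)\ge s(k+\varepsilon n)-\frac{\varepsilon n}4.$$
This is impossible, since $s\ge1$. ∎

## 7. Proof of Theorem 3

**(a)** Put $t=L+1$. We first choose a polynomial $\pi$ of degree $g\le cn/Q$ and a group $G$ of order $Q$.

- If $Q\mid q$, let $\pi$ be the vanishing polynomial of an additive subgroup of order $g=q/Q$. It is additive, and maps $\mathbb F_q$ onto an additive group $G$ of order $Q$.
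- If $Q\mid q-1$, let $\pi=X^g$ with $g=(q-1)/Q$. It maps $\mathbb F_q^*$ onto a multiplicative group $G$ of order $Q$.

For $Q>t^3$, we can greedily choose distinct $u_1,\dots,u_t\in G$ whose sums $u_i+u_j$, or products $u_iu_j$, are distinct for $i<j$. In the additive case, put $\ell_i(x)=u_ix-u_i^2$. In the multiplicative case, put $\ell_i(x)=x/u_i+u_i$. The lines $\ell_i$ and $\ell_j$ cross at $u_i+u_j$ or $u_iu_j$, respectively. This gives $\binom t2$ distinct crossing points in $G$.

Translate $\pi$ by an element of $G$, additively or multiplicatively. By averaging, some translate maps at least $m_0=\lceil\binom t2(n-1)/Q\rceil$ points of $S$ to crossing points. Call this translate $\pi$, and let $S_1$ consist of $m_0$ such points. For large $Q$ and $n$, we can choose $S_0\subseteq S\setminus S_1$ of size $k-1-g$, leaving at least $tm_0$ points of $S$ unused. The polynomials
$$f_i=\ell_i(\pi(X))\prod_{a\in S_0}(X-a)$$
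are distinct and have degree less than $k$.

Let $y$ be zero on $S_0$. At each point of $S_1$, let it take the common value of the two polynomials that cross there. Assign each unused point to one $f_i$, and let $y$ agree with $f_i$ there. There are enough unused points to make the $t$ agreement counts so obtained differ by at most one. Their sum is
$$n+L(k-1-g)+m_0\ge n+Lk+\frac{Ln}Q\Big(\frac{L+1}2-c\Big)-O(L^2).$$
Take $\varepsilon=(\frac{L+1}2-c)/(2Q)$. For large $n$, every $f_i$ has at least $(n+L(k+\varepsilon n))/(L+1)$ agreements. So all $L+1$ codewords lie within distance $\frac L{L+1}(n-k-\varepsilon n)$ of $y$.

**(b)** Write $q=2^m$, and choose an integer $b$ with $\frac{1-R}{6\varepsilon}<2^b\le\frac{1-R}{3\varepsilon}$. Then $g=q/4^b\le\varepsilon n$. Choose $S_0\subset S$ of size $k-1-g$, and let $v$ be its vanishing polynomial.

There are at least $2^{b(m-b)}$ subspaces of $\mathbb F_q$ of codimension $b$ over $\mathbb F_2$. Each has a coset containing at least $(1-R)n/2^b\ge3\varepsilon n$ points of $S\setminus S_0$. The vanishing polynomial of such a coset has the form
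$$\pi=X^{2^{m-b}}+\sum_{i<m-b}\alpha_iX^{2^i}+\beta.$$
By pigeonhole, at least $q/2^{b^2}$ of these polynomials share the $b-1$ coefficients $\alpha_i$ with $m-2b<i<m-b$. Their differences have degree at most $g$.

Fix one of them, $\pi_0$. The polynomials $(\pi_0-\pi)v$ are distinct and have degree less than $k$. Each agrees with $\pi_0v$ on at least $k-1-g+3\varepsilon n\ge k+\varepsilon n$ points of $S$. ∎
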